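\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\E{\mathbb{E}}
\def\T{\mathcal{T}}
\def\B{\mathcal{B}}
\def\F{\mathcal{F}}
\def\Sp{\operatorname{Sp}}
\def\SO{\operatorname{SO}}
\def\cs{\operatorname{cs}}
\def\ks{\operatorname{ks}}
\def\ad{\operatorname{ad}}
\def\ind{\operatorname{ind}}
\def\ch{\operatorname{ch}}
\def\eps{\varepsilon}

\begin{document}

\title{Sp(2)-instantons and fake four-tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every homeomorphism from a smooth $4$-manifold to the torus $T^4$ has vanishing Casson-Sullivan invariant. Consequently, every smooth homotopy $4$-torus is smoothly $s$-cobordant to the standard one, and the fake tori of Hsiang-Shaneson and Wall have no counterpart in dimension four. The proof lifts the obstruction to an integer attached to the reducible solutions of a modified anti-self-duality equation. A quaternionic symmetry then forces this integer to be zero.
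\end{abstract}

\maketitle

\section{Introduction}

In 1969, Hsiang and Shaneson \cite{HS} and Wall \cite{Wall} classified the piecewise linear manifolds equipped with a homotopy equivalence to the torus $T^n$, for $n\geq 5$. The classes correspond to the elements of $H^3(T^n;\Z/2)$. The non-zero elements give the \emph{fake tori}, which lie behind the failure of the Hauptvermutung for manifolds \cite{KS}. In dimension three there are no fake tori, by the work of Waldhausen and Perelman.

In dimension four, where piecewise linear and smooth structures are equivalent, surgery theory predicts a fake torus for each of the fifteen non-zero elements of $H^3(T^4;\Z/2)$. The geometric step that would produce them, Wall's realization theorem, is not available in this dimension. We show that none of them exists.

The problem can be stated as follows. A homeomorphism $h\colon X\to X_0$ of closed smooth $4$-manifolds has a mapping cylinder, which is a topological $5$-manifold with smooth boundary. Its relative Kirby-Siebenmann class, viewed as an element
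$$\cs(h)\in H^3(X_0;\Z/2),$$
is called the Casson-Sullivan invariant of $h$; see \cite{Galvin}. Freedman and Quinn \cite[Section 11.5]{FQ} proved that any homotopy equivalence $X\to T^4$ is homotopic to a homeomorphism $h$. The class $\cs(h)$ is the four-dimensional version of the invariant of Hsiang-Shaneson and Wall. It compares the Rokhlin invariants of smooth hypersurfaces in $X$ with those of the corresponding subtori of $T^4$.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth $4$-manifold and $h\colon X\to T^4$ a homeomorphism. Then $\cs(h)=0$. The same holds with $T^4$ replaced by $T^2\times\Sigma$, for any closed, connected, oriented surface $\Sigma$.
\end{theorem}

\begin{corollary}\label{cor:scob}
Every closed smooth $4$-manifold $X$ homotopy equivalent to $T^4$ is smoothly $s$-cobordant to $T^4$, and $X\times S^1$ is diffeomorphic to $T^5$. In particular, no fake $5$-torus is the product of a $4$-manifold with a circle.
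\end{corollary}

We do not claim that $X$ itself is diffeomorphic to $T^4$. Theorem~\ref{thm:main} is deduced from a statement about manifolds that fiber over the circle:

\begin{theorem}\label{thm:fiber}
Let $N$ be a closed, connected $3$-manifold that embeds smoothly in $S^4$. Suppose that every flat $\Sp(2)$-connection on $N$ has Chern-Simons invariant zero in $\R/\Z$. Let $X_0$ be a smooth bundle over $S^1$ with fiber $N$. Then $\langle \cs(h),[N]\rangle=0$ for every homeomorphism $h$ from a smooth $4$-manifold to $X_0$.
\end{theorem}

These results are unstable. Wall realization holds after taking connected sums with copies of $S^2\times S^2$ \cite{CS}; see also \cite{Scharlemann}. In fact, Galvin \cite{Galvin} showed that every class is the Casson-Sullivan invariant of a self-homeomorphism of $T^4\#(S^2\times S^2)$. The results also depend on the whole fundamental group. If $Y$ is the Poincar\'e sphere, then $S^1\times(T^3\#Y)$ and all its abelian covers have the same homology as the corresponding covers of $T^4$, but its Rokhlin invariants are those of a fake torus.

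The closest earlier work is the program of Furuta-Ohta \cite{FO}, Ruberman-Saveliev \cite{RSsurvey} and Mrowka-Ruberman-Saveliev \cite{MRS}, which aims to express the Rokhlin invariants of hypersurfaces through counts of flat connections. For homology $4$-tori, Ruberman and Saveliev \cite{RStori} showed that a certain sum of Rokhlin invariants, taken over spin structures, is determined by the cup product. That sum does not detect $\cs(h)$, as the example above shows.

Our argument resembles Manolescu's disproof of the Triangulation Conjecture \cite{Man}, where the task is also to show that a Rokhlin invariant vanishes. Manolescu enlarges the symmetry group of the Seiberg-Witten equations from $S^1$ to $\operatorname{Pin}(2)\subset\Sp(1)$. He passes to a finite-dimensional model in which this group acts freely away from the reducibles, and extracts an integer $\beta$ by localizing there. Because the Dirac operator is quaternionic, $\beta$ lifts the Rokhlin invariant, and a separate property of $\beta$ forces it to be zero. Since we must use the fundamental group, we work with non-abelian gauge theory.

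Our argument draws on Donaldson's study of instantons of charge one \cite{Donaldson}, together with Taubes' extensions of it to indefinite manifolds \cite{TaubesIndef} and to periodic ends \cite{TaubesPer}. From $h$ we build a closed spin manifold $M$ with a long periodic neck. Topologically it is a connected sum $Q_-\#Q_+$, where $\sigma(Q_-)/8$ reduces to $\langle\cs(h),[N]\rangle$. We solve the anti-self-duality equation on $M$ modulo a finite-dimensional space of forms. Inside the $\Sp(1)$ moduli space of charge one we find a closed spin $4$-manifold $P$. It carries a quaternionic index bundle $I$, and we show that
\begin{equation}\label{eq:key}
c_2(I)[P]=\tfrac32\bigl(\sigma(P)-d\,\sigma(Q_-)\bigr),\qquad d \text{ odd}.
\end{equation}
By Rokhlin's theorem, $c_2(I)[P]/12$ is an integer that lifts $\langle\cs(h),[N]\rangle$. We then enlarge the structure group to $\Sp(2)$. The points of $P$ become reducible solutions with an extra $\Sp(1)$ symmetry, and $I$ describes their normal directions. The symmetry acts freely on the nearby irreducibles, and this yields $c_2(I)[P]=0$. Regarding one moduli space as the reducible locus of another is a device familiar from the $\SO(3)$-monopole program \cite{PT,FL}.

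\section{Models of type Sp(2)}\label{sec:models}

This section contains the finite-dimensional equivariant topology that we need. It will be applied to gauge theory in Section~\ref{sec:gauge}.

\subsection{Definitions}
Let $G=\Sp(2)$, with subgroups
$$G_1=\Sp(1)\times 1,\qquad G_2=1\times\Sp(1),\qquad G_0=\{\pm1\}\times\Sp(1).$$
We write $\R$ and $\HH$ for the trivial and the standard representation of $G_2$. Note that $G_2$ acts freely on $\HH^b-\{0\}$.

\begin{definition}\label{def:model}
A \emph{model of type $\Sp(2)$} is a smooth equivariant map $s\colon\T\to V$ with compact zero set, from an oriented $G$-manifold to an oriented real representation. We require that $-1\in G$ act trivially on $\T$ and $V$, that $\dim\T-\dim V=11$, and that:
\begin{enumerate}[(a)]
\item Every zero of $s$ is either \emph{irreducible}, with stabilizer $\{\pm1\}$, or \emph{reducible}, with stabilizer conjugate to $G_0$;
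\item At a zero $x$ fixed by $G_2$, the kernel and the cokernel of $ds\colon T_x\T/T_x(Gx)\to V$ are sums of copies of $\R$ and $\HH$, and they contain the same number of copies of $\HH$;
\item Near the zero set, the principal $\SO(3)$-bundle $\T^{G_2}\to\T_0:=\T^{G_2}/G_1$ lifts to an $\Sp(1)$-bundle.
\end{enumerate}
\end{definition}

We are free to shrink $\T$ to an invariant neighborhood of $s^{-1}(0)$. Over $\T^{G_2}$, decompose $V$ and the normal spaces to the orbits under $G_2$, into a trivial part, an $\HH$-isotypic part, and a remainder. By (b), we may assume that $ds$ is an isomorphism between the remainders.

The trivial part of $s$ defines a section $s_0$ of a vector bundle on $\T_0$. Reducible orbits have dimension seven, so the zero set of a small transverse perturbation of $s_0$ is a closed $4$-manifold $P$. We call $P$ the \emph{reducible locus}. It inherits an orientation from $\T$ and $V$, because the orbits and the $\HH$-isotypic parts are canonically oriented.

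Apply $\operatorname{Hom}_{G_2}(\HH,\cdot)$ to the two $\HH$-isotypic parts. Using (c), we obtain quaternionic vector bundles $U'$ and $V'$ of equal rank on $\T_0$. The difference $I=[U']-[V']$ is the \emph{normal index}.

\subsection{A vanishing result}

\begin{proposition}\label{prop:vanish}
For any model of type $\Sp(2)$ we have $c_2(I)[P]=0$.
\end{proposition}

\begin{proof}
We will change $s$ by equivariant perturbations that are $C^1$-small and compactly supported. These preserve condition (a). Indeed, on a slice through a reducible zero, choose coordinates $(u,q,z)$ according to the three parts. By the implicit function theorem, the remainder component of the equation determines $z$ as an equivariant function of $(u,q)$. This function vanishes when $q=0$. Hence a zero that is not fixed by $G_2$ has $q\neq0$, and is irreducible. Away from the reducibles, irreducibility is an open condition.

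First make $s_0$ transverse. Along $P$, the derivative of $s$ gives a quaternionic linear map $L\colon U'\to V'$. By adding a term linear in $q$, we can make $L$ generic. Square quaternionic matrices of corank $j$ have codimension $4j^2$. Thus $L$ is invertible except at finitely many points $p_i$, where it meets the locus of corank one transversely. The class $I$ is then a sum of Bott generators supported at the $p_i$, so the signed count of these points is $\pm c_2(I)[P]$.

There are no irreducible zeros near a point where $L$ is invertible. On a slice at $p_i$, the implicit function theorem reduces $s$ to a $G_2$-equivariant map
$$g\colon\R^4\times\HH\to\HH,\qquad g(u,q)=\ell(u)q+O(|q|^2).$$
Here $G_2$ acts on the right, $u$ is an oriented coordinate on $P$, and $\ell$ is a local diffeomorphism with $\ell(0)=0$, whose degree is the sign of $p_i$. Each orbit has a unique representative with $q=\tau$ real and non-negative. We can write $g(u,\tau)=\tau g'(u,\tau)$, with $g'$ smooth and $g'(u,0)=\ell(u)$. Therefore, the irreducible zeros near $p_i$ are transverse, and their orbits form a single arc, parametrized by $\tau>0$. Along the arc, $\partial_u g$ is approximately $\tau\, d\ell$. So the induced orientation of the arc is $\deg(\ell)\,\partial_\tau$, up to a universal sign.

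The group $G/\{\pm1\}$ acts freely near the remaining zeros, and we can make them transverse by a perturbation supported away from the reducibles. The orbits of irreducible zeros, together with the $p_i$, now form a compact oriented $1$-manifold. Its oriented boundary consists of the $p_i$ with their signs, so the signed count is zero.
\end{proof}

\section{Instantons modulo a positive subspace}\label{sec:gauge}

We work under the hypotheses of Theorem~\ref{thm:fiber}. We first construct the manifold $M$ and the equations on it. Next we prove compactness, and obtain a model of type $\Sp(2)$. Finally, we compute the characteristic numbers of its reducible locus.

\subsection{The manifold}\label{sec:manifold}
Use $h$ to identify the infinite cyclic cover of $X$ with $N\times\R$, and write $Z$ for $N\times\R$ with the resulting smooth structure. Choose a smooth, closed, connected hypersurface $Y\subset Z$ separating the ends, and choose $a$ so that $Y\subset K:=N\times(-a,a)$. Let $T$ be an orientation-preserving deck transformation that increases the $\R$-coordinate by more than $2a$. Set $Y_i=T^iY$ and $K_i=T^iK$.

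The hypersurface $Y$ cuts $N\times[-a,a]$ into two topological manifolds, $C_-$ on the left and $C_+$ on the right. Their Kirby-Siebenmann invariants add up to zero, and we have
\begin{equation}\label{eq:ks}
\ks(C_+)=\ks(C_-)=\langle\cs(h),[N]\rangle.
\end{equation}
To see the second equality, embed $C_-$ in the cover $Z\times[0,1]$ of the mapping cylinder, as the graph of a function equal to $0$ exactly on $Y$ and to $1$ exactly on $N\times\{-a\}$. We can arrange that the graph is bicollared. It meets both boundary components in smooth hypersurfaces, and it represents $[N]\times[0,1]$. The Kirby-Siebenmann class is compatible with restriction to open sets and with multiplication by $\R$, so \eqref{eq:ks} follows.

Let $\kappa\in\{0,1\}$ be the common value in \eqref{eq:ks}. Let $Q_-$ be the connected sum of $\kappa$ copies of Freedman's $E_8$-manifold with a large number of copies of $S^2\times S^2$, and let $Q_+=-Q_-$. A compact connected $4$-manifold with vanishing Kirby-Siebenmann invariant becomes smoothable after adding copies of $S^2\times S^2$ \cite[Section 8.6]{FQ}. We can therefore fix smooth structures on $C_\pm\#Q_\pm$.

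Write $S^4=W_-\cup_N W_+$. For a large integer $L$, consider the part of $N\times\R$ that extends from $T^{-L}C_-$ to $T^LC_+$. It is the product of $N$ with an interval. Attach $W_\pm$ to its ends using the product coordinates, and form connected sums with $Q_\pm$ inside $T^{\pm L}C_\pm$. The result is a closed manifold
$$M=W_-\cup(C_-\#Q_-)\cup Z_{[-L,L]}\cup(C_+\#Q_+)\cup W_+,$$
where $Z_{[-L,L]}\subset Z$ is the region between $Y_{-L}$ and $Y_L$. All five pieces are smooth, so $M$ is smooth. It is homeomorphic to $Q_-\#S^4\#Q_+$. Thus it is simply connected and spin, and has signature zero.

Let $Q_\pm^\circ\subset M$ be the compact punctured summands. Adding open collars gives simply connected open sets $\Omega^*_\pm$, with closures in the interior of $C_\pm\#Q_\pm$. Choose smooth, compact, connected domains $\Omega_\pm\subset\Omega_\pm^*$ containing $Q^\circ_\pm$ in their interiors. Let $b^+=b^+(M)$. Choose closed $2$-forms $h_1,\dots,h_{b^+}$ with
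$$\int_M h_i\wedge h_j=\delta_{ij},$$
such that $b^+(Q_\pm)$ of them are supported in the interior of $Q^\circ_\pm$.

We give $M$ a metric that agrees with a fixed $T$-invariant metric on $Z_{[-L,L]}$, and is independent of $L$ near the closures of $\Omega_\pm^*$. We arrange that $Z_{[-L,L]}$ contains a Euclidean ball of radius $2$. The self-dual parts $h_i^+$ form a basis for a complement to the image of $d^+$. Indeed, if a combination $h$ of the $h_i$ has $h^+=d^+\alpha$, then $h-d\alpha$ is anti-self-dual, so $\int h\wedge h\leq0$ and $h=0$.

\subsection{The equations}
Let $n\in\{1,2\}$, and let $E\to M$ be a quaternionic Hermitian bundle of rank $n$. Its \emph{charge} is $c_2(E)[M]$. We use connections of class $L^2_3$ and gauge transformations of class $L^2_4$. Unmarked norms are $L^2$ norms, and $\|F_A\|^2$ is the \emph{energy} of $A$. We normalize the inner product on $\mathfrak{sp}(n)$ so that the charge is the integral of
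$$q(A)=|F_A^-|^2-|F_A^+|^2.$$
Until Section~\ref{sec:degree}, the letter $C$ denotes constants that depend only on $\Omega_\pm\subset\Omega_\pm^*$ and the forms $h_i$. In particular, they do not depend on $L$.

We use the following consequences of Uhlenbeck's theorems \cite{Uhl}; see also \cite[Sections 2.3 and 4.4]{DK}.
\begin{enumerate}[(U1)]
\item A connection of small energy on a ball has a Coulomb gauge in which $\|A\|_{L^4}\leq C\|F_A\|$. A pointwise bound on $F_A^+$ then gives interior $L^p_1$ bounds for all $p$.
\item Hence, if the energies of a sequence tend to zero on an open set and $F^+$ is uniformly bounded, a subsequence converges up to gauge to a flat connection. The convergence is in $C^0_{loc}$, and in $C^\infty_{loc}$ where $F^+=0$.
\item On $M$, an $L^4$ bound on the curvature gives weak $L^4_1$ compactness up to gauge.
\end{enumerate}

In the next two lemmas, $\Omega$ is either of the $\Omega_\pm$. We consider $\nabla_A^*\nabla_A$ on $E|_\Omega$ with Neumann boundary conditions, and count multiplicities over $\HH$. For $L^2$ products of eigensections, we scale the measure on $\Omega$ to have mass one.

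\begin{lemma}\label{lem:eigen}
Let $\Gamma$ be the span of the eigensections with eigenvalues at most $\nu\leq1$, and let $e\colon\Omega\times\Gamma\to E|_\Omega$ be the evaluation map. Then
$$|e|\leq C,\qquad \|\nabla_Ae\|+\|e^*e-1\|\leq C\sqrt\nu.$$
There is $\nu_0>0$, independent of $A$, such that $\dim_\HH\Gamma\leq n$ when $\nu\leq2\nu_0$.
\end{lemma}

\begin{proof}
By Kato's inequality, the length of an eigensection is a weak subsolution of the scalar Neumann problem. Moser iteration bounds it pointwise by $C$ times its $L^2$ norm. Take orthonormal eigensections $s_1,\dots,s_k\in\Gamma$, with $k\leq n+1$. Their pointwise Gram matrix has mean value $1$, and its derivative has norm at most $C\sqrt\nu$. By the Poincar\'e inequality, it is within $C\sqrt\nu$ of $1$ in $L^2$. If $k=n+1$, the matrix is everywhere singular, which is impossible for small $\nu$. This proves the lemma for $\nu\leq 2\nu_0$, the only case used below. For general $\nu\leq1$, heat kernel domination bounds $\dim\Gamma$, and the same estimates apply.
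\end{proof}

\begin{lemma}\label{lem:frame}
If $B$ is a connection on $\Omega^*$ and $\rho=\|F_B\|_{L^2(\Omega^*)}$ is sufficiently small, there is a bundle map $u\colon\Omega\times\HH^n\to E|_\Omega$ with $|u|\leq C$ and $\|\nabla_Bu\|+\|u^*u-1\|\leq C\rho$.
\end{lemma}

\begin{proof}
Cover $\Omega$ by finitely many small convex balls. Since $\Omega^*$ is simply connected, we can add finitely many such balls in $\Omega^*$ so that every loop in the nerve of the first family is null-homotopic in the nerve of the whole family. On each ball, (U1) gives an orthonormal frame $u_\alpha$ with $\|\nabla_Bu_\alpha\|\leq C\rho$. By the Poincar\'e inequality, the transition functions $u_\alpha^*u_\beta$ are within $C\rho$, in $L^2$, of constants $g_{\alpha\beta}\in\Sp(n)$. These constants satisfy the cocycle condition up to an error $C\rho$.

Change the frames by constants, so that $g_{\alpha\beta}=1$ along a maximal tree in the nerve of the first family. The null-homotopies show that $|g_{\alpha\beta}-1|\leq C\rho$ on all the edges of that nerve. Now take $u=\sum\chi_\alpha u_\alpha$, for a partition of unity $\{\chi_\alpha\}$ on $\Omega$.
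\end{proof}

Let $\nu(A)$ be the larger of the $n$th eigenvalues on $\Omega_-$ and $\Omega_+$. When $\nu(A)<\nu_0$, let $\Gamma_\pm(A)$ be the span of the first $n$ eigensections, with evaluation map $e_\pm$. By Lemma~\ref{lem:eigen}, the next eigenvalue exceeds $2\nu_0$. Thus $\Gamma_\pm(A)$ depends smoothly and gauge equivariantly on $A$. We write $\Gamma_i$ and $e_i$ for the objects on the side where $h_i$ is supported.

Fix a small $\eps>0$. A \emph{configuration} is a pair $(A,\xi)$, where $\nu(A)<\nu_0$ and $\xi=(\xi_i)\in\bigoplus_i\mathfrak{sp}(\Gamma_i(A))$ satisfies $|\xi|<\eps$. It determines a $2$-form with values in $\ad E$:
$$\phi=\sum_i h_i\otimes e_i\xi_ie_i^*.$$
A \emph{solution} is a configuration such that
\begin{equation}\label{eq:asd}
\F(A,\xi):=F_A^+-\phi^+=0.
\end{equation}
On the support of $h_i$, the map $e_i$ has one more derivative than $A$. Hence the new term has compact derivative, and \eqref{eq:asd} is Fredholm modulo gauge.

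By Lemma~\ref{lem:eigen}, we have $|\phi|\leq C|\xi|$. After decreasing $\nu_0$, we also have
\begin{equation}\label{eq:pos}
\|\phi^+\|^2-\|\phi^-\|^2=\sum_{i,j}\int h_i\wedge h_j\,\langle e_i\xi_ie_i^*,e_j\xi_je_j^*\rangle\geq\tfrac12|\xi|^2.
\end{equation}
We take $\eps<1/5$ so small that $\|F_A^+\|^2<1/20$ for all solutions. Then solutions have non-negative charge, and those of charge one have energy less than $11/10$.

\subsection{Compactness}
We must show that the solutions of interest stay away from the boundary of the space of configurations.

\begin{definition}\label{def:loc}
Let $0\leq\eta\leq\eps$. A solution of charge zero or one is \emph{$\eta$-localized} if there is an open set $O\subset M$ with $\bigl|\int_{M-O}q(A)\bigr|\leq\eta^2$, such that either:
\begin{enumerate}[(i)]
\item $O$ is disjoint from $\Omega_\pm^*$; or
\item $O$ is a ball of radius at most $\eta$, and $A|_{M-O}$ extends over $O$, possibly in another bundle, with energy at most $\eta^2$ in $O$.
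\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:apriori}
If $\eps$ is sufficiently small, independently of $L$, every $\eta$-localized solution satisfies
$$|\xi|+\|F_A\|_{L^2(M-O)}+\sqrt{\nu(A)}\leq C\eta.$$
In particular, solutions of charge zero are flat and have $\xi=0$.
\end{proposition}

\begin{proof}
The hypothesis on $q(A)$ gives $\|F_A^-\|_{L^2(M-O)}\leq\|\phi^+\|+\eta$. Hence $\|F_A\|_{L^2(M-O)}\leq C(|\xi|+\eta)$. Apply Lemma~\ref{lem:frame} to $A$ in case (i), and to the extension in case (ii). In case (ii), multiply $u$ by a cut-off function $\chi$ that vanishes on $O$ and equals $1$ outside the ball of twice the radius, with $\|d\chi\|\leq C\eta$ on $\Omega_\pm$. The min-max principle gives
\begin{equation}\label{eq:nu}
\nu(A)\leq C(|\xi|+\eta)^2.
\end{equation}

We have $e_i^*F_Ae_i=d(e_i^*\nabla_Ae_i)-(\nabla_Ae_i)^*\wedge\nabla_Ae_i$. The forms $h_i$ are closed and the $\xi_i$ are constant, so Stokes' theorem shows that
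$$\bigl|\langle F_A^+,\phi^+\rangle-\langle F_A^-,\phi^-\rangle\bigr|=\Bigl|\int\langle F_A\wedge\phi\rangle\Bigr|\leq C\nu(A)|\xi|.$$
The contribution of $O$ to $\langle F_A^-,\phi^-\rangle$ is zero in case (i), and at most $C\eta^2|\xi|$ in case (ii). Since $F_A^+=\phi^+$, we get
$$\|\phi^+\|^2\leq(\|\phi^+\|+\eta)\|\phi^-\|+C\bigl(\eta^2+\nu(A)\bigr)|\xi|.$$
Combining this with \eqref{eq:pos} and \eqref{eq:nu}, we find
$$\tfrac14|\xi|^2\leq\|\phi^+\|\bigl(\|\phi^+\|-\|\phi^-\|\bigr)\leq C|\xi|\bigl(\eta+|\xi|^2\bigr).$$
For small $\eps$ this implies $|\xi|\leq C\eta$, and the other bounds follow. For the last assertion, take $O$ empty and $\eta=0$.
\end{proof}

From now on $\eps$ is fixed, and the charge is one. Choose a smooth function $\psi\colon M\to[-1,1]$, equal to $-1$ to the left of $Y_0$ and to $1$ to the right of $Y_1$. Set
$$t(A)=\int_M\psi|F_A|^2,\qquad m(A)=\int_M|F_A|^4.$$
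The next lemma is the only place where we use the periodicity of $Z$ and the hypothesis on Chern-Simons invariants.

\begin{lemma}\label{lem:neck}
Given $\eta>0$, if $L$ is sufficiently large, every solution with $t(A)=0$ is $\eta$-localized as in case (i).
\end{lemma}

\begin{proof}
A flat connection on $K\simeq N$ has Chern-Simons invariant zero on $Y$, because $Y$ is homologous to $N$. By (U2), there is $\delta>0$ such that any anti-self-dual connection on $K$ of energy less than $\delta$ has Chern-Simons invariant on $Y$ within $\eta^2/2$ of zero.

The sets $K_i$ with $|i|<L$ are disjoint and isometric to $K$, and $A$ is anti-self-dual on them. If $L>2+2/\delta$, there are $i<0$ and $j>1$ such that $A$ has energy less than $\delta$ on $K_i$ and $K_j$. Cut $M$ along $Y_i$ and $Y_j$. The integral of $q(A)$ over each outer piece is within $\eta^2/2$ of an integer. This integer is non-negative, since $\|F_A^+\|^2<1/20$. If it were positive, that piece would carry energy at least $9/10$, out of a total less than $11/10$, and $t(A)$ could not vanish. So both integers are zero, and we can take $O$ to be the middle piece.
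\end{proof}

\begin{lemma}\label{lem:bubble}
Fix $L$, and let $(A_j,\xi_j)$ be solutions with $m(A_j)\to\infty$. After passing to a subsequence, they are $\eta_j$-localized as in case (ii), with $\eta_j\to0$ and with the balls centered at a fixed point $x$. Thus $\xi_j\to0$ and $|F_{A_j}|^2\to\delta_x$. Up to gauge, $A_j$ converges to the trivial connection in $C^0_{loc}(M-\{x\})$.
\end{lemma}

\begin{proof}
We may assume that the measures $|F_{A_j}|^2$ converge. The limit has an atom $x$, for otherwise (U1) would bound $m(A_j)$. Choose $r_j\to0$ so slowly that the energy in $B_{r_j}(x)$ tends to the mass of the atom, and the energy in $B_{4r_j}(x)-B_{r_j/4}(x)$ tends to zero. Apply (U2) to the rescaled annuli. We obtain gauges on $B_{2r_j}(x)-B_{r_j/2}(x)$ in which $r_j|A_j|\to0$ uniformly.

Cutting off in these gauges gives the required extensions over $O=B_{r_j}(x)$. It also shows that $\int_Oq(A_j)$ tends to an integer. Since $F^+_{A_j}$ is bounded, this integer is the mass of the atom, so it equals one. Hence $\int_{M-O}q(A_j)\to0$. The other claims follow from Proposition~\ref{prop:apriori}, (U2), and the simple connectivity of $M$.
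\end{proof}

When $m(A)$ is large, we can therefore define a \emph{center} $c(A)\in M$: embed $M$ in a Euclidean space, and project the center of mass of $|F_A|^2$ to $M$. Fix a small $r>0$ such that the closed $3r$-neighborhoods $\Omega'_\pm$ of $Q^\circ_\pm$ lie in the interiors of $\Omega_\pm$.

\begin{lemma}\label{lem:choices}
We can choose $\eta$, then $L$, and then $m_0$, so that every solution with $t=0$ or $m\geq m_0$ satisfies $|\xi|\leq\eps/2$ and $\nu(A)\leq\nu_0/2$, and so that for $n=1$:
\begin{enumerate}[(a)]
\item If $t=0$, then $e_\pm$ is invertible on $\Omega'_\pm$;
\item If $m\geq m_0$, then $e_\pm$ is invertible on $\Omega'_\pm-B_r(c)$. When $B_r(c)\subset\Omega'_\pm$, the bundle $E$ has relative charge one on this ball, with respect to the trivialization $e_\pm$ on its boundary;
\item If $m\geq m_0$ and $c\in\Omega'_\pm$, then $\pm t>1/2$.
\end{enumerate}
\end{lemma}

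\begin{proof}
The bounds on $\xi$ and $\nu(A)$, and part (c), follow from the last three results. For (a) and (b), consider a sequence of solutions that are $\eta_j$-localized with $\eta_j\to0$, either as in case (i) or as in Lemma~\ref{lem:bubble}. On $\Omega^*_\pm$, away from at most one point, a subsequence converges to the trivial connection, with local $L^p_1$ bounds. By interior elliptic estimates and Lemma~\ref{lem:eigen}, the maps $e_\pm$ then converge locally uniformly to a constant isometry. In the second case, all the charge concentrates at the exceptional point. This proves (a) and (b).
\end{proof}

Fix these choices. Let $\vartheta\colon\R\to[0,3]$ be smooth, equal to $0$ on $(-\infty,m_0]$ and to $3$ on $[m_0+1,\infty)$. Set
$$f(A)=t(A)+\vartheta(m(A)).$$

\begin{proposition}\label{prop:compact}
Modulo gauge, the set of solutions with $f=0$ is compact. So is the set of solutions with $m_0\leq m\leq m_1$, for any $m_1$.
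\end{proposition}

\begin{proof}
If $f=0$, then $m\leq m_0+1$, and either $t=0$ or $m\geq m_0$. Thus (U3) applies to both sets. Weak $L^4_1$ convergence implies strong $L^4$ convergence, under which the eigenvalues and the spaces $\Gamma_\pm$ converge. By Lemma~\ref{lem:choices}, the limit is again a configuration. Elliptic bootstrapping in Coulomb gauge gives convergence in $L^2_3$.
\end{proof}

\subsection{Finite-dimensional approximation}
Since $M$ is spin, a bundle whose structure group reduces to $\operatorname{U}(n)\subset\Sp(n)$ has even charge $2c_2-c_1^2$. In particular, for $n=1$ all configurations are irreducible. Let $\B$ be the Hilbert manifold of their gauge equivalence classes.

For a family of bundles $R$ with connections on $M$, we write $\ind(R)$ for the index bundle of $d^*\oplus d^+$ coupled to $R$.

\begin{lemma}\label{lem:spin}
There is a universal $\Sp(1)$-bundle $\E\to\B\times M$. Moreover, for any family $\E'$ of $\Sp(n)$-bundles on $M$, the real virtual bundle $\ind(\ad\E')$ has $w_1=w_2=0$.
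\end{lemma}

\begin{proof}
The first statement is known; compare \cite{AMR}. The spinor bundles $S^\pm$ are quaternionic, so the Dirac operator on $S^\pm\otimes_\HH E$ is real. Its index is $-1$. The action of the gauge group on the orientations of its determinant line is therefore a homomorphism to $\{\pm1\}$ that is non-trivial on $-1$. The kernel acts freely on configurations, with quotient $\B$, and this gives $\E$.

The operator $d^*\oplus d^+$ has the symbol of the Dirac operator coupled over $\HH$ to $S^+$. In quaternionic $K$-theory, $S^+$ differs from the trivial line bundle by a class supported near a point $y\in M$. By the index theorem for real families \cite{AS}, the class $\ind(\ad\E')$ is the sum of a multiple of $\ad\E'_y$ and the index of the Dirac operator coupled to $\ad\E'$. The first summand is spin because $\Sp(n)$ is simply connected. The second is spin because it is quaternionic.
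\end{proof}

The spaces $\Gamma_\pm$ descend, along with $\E$, to quaternionic line bundles on $\B$.

Now let $n=2$, and consider configurations together with a framing of $E$ at a point, modulo gauge. They form a Hilbert manifold with an action of $G$. The pair $(\F,f)$ is an equivariant Fredholm section of a Hilbert bundle on it, with compact zero set. Its index is
$$12-10(1+b^+)+10b^++10-1=11.$$
By compactness and the Peter-Weyl theorem, there are a finite-dimensional representation $V$ of $G/\{\pm1\}$ and an equivariant bundle map $\iota$, from the trivial bundle with fiber $V$, that surjects onto the cokernels along the zero set. Near that set, the pairs $(z,v)$ with $(\F,f)(z)=\iota_z(v)$ form a finite-dimensional $G$-manifold $\T$. Let $s\colon\T\to V$ be the projection.

\begin{proposition}\label{prop:model}
The map $s$ is a model of type $\Sp(2)$. Its reducible locus $P$ is spin, and maps to an arbitrarily small neighborhood of $\{\F=0,\ f=0\}\subset\B$. On $P$ we have
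\begin{equation}\label{eq:bundles}
TP+\R=\ind(\ad\E)+\sum_i\ad\Gamma_i,\qquad I=\ind(\E)+\sum_i\Gamma_i.
\end{equation}
\end{proposition}

\begin{proof}
The virtual bundle $T\T-V$ is the index bundle of $(\F,f)$. It is orientable, by Lemma~\ref{lem:spin} and because the bundles $\ad\Gamma_i$ are orientable.

Suppose that a solution is fixed by a non-central gauge transformation. The centralizer of a non-central element of $\Sp(2)$ is conjugate into $\operatorname{U}(2)$ or into $\Sp(1)\times\Sp(1)$. The first case is excluded by the parity of the charge. In the second, $A$ splits as a sum of two $\Sp(1)$-connections. By Lemma~\ref{lem:eigen}, each summand contributes one dimension to $\Gamma_\pm$. Also, $\xi$ is block diagonal. So both summands are solutions, of charges one and zero. By Proposition~\ref{prop:apriori}, the second is the trivial connection $\theta$, with $\xi=0$. The stabilizer is then conjugate to $G_0$. This proves condition (a) of Definition~\ref{def:model}.

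The framed configurations fixed by $G_2$ are those of the form $(A\oplus\theta,\xi\oplus0)$, with compatible framings. Their quotient by $G_1$ is $\B$, so (c) follows from Lemma~\ref{lem:spin}.

At such a solution, the linearization on the Coulomb slice has three blocks. The upper diagonal block is the linearization of the $\Sp(1)$ problem, and $G_2$ acts trivially on it. The lower diagonal block is
$$(a,\xi')\mapsto d^+a-\sum h_i^+\xi'_i,\qquad d^*a=0,$$
which is an isomorphism. The off-diagonal block is $\HH$-isotypic. Together with the Coulomb condition, it is a compact perturbation of $d_A^*\oplus d_A^+$ on $E$, with the summand $\bigoplus\Gamma_i$ added to the domain. Its complex index is $2-2(1+b^+)+2b^+=0$. This proves (b) and \eqref{eq:bundles}. Finally, $P$ is spin by \eqref{eq:bundles} and Lemma~\ref{lem:spin}.
\end{proof}

\subsection{The degree of the center map}\label{sec:degree}
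From now on $n=1$. The conclusions (a)--(c) of Lemma~\ref{lem:choices} are open conditions, so we may assume that they hold on $P$, with (a) applying wherever $m\leq m_0$. Let $U$ be the open $2r$-neighborhood of $Q_-^\circ$, and set
$$P'=\{m>m_0,\ c\in U\}\subset P.$$
By Lemma~\ref{lem:choices}(c), the closure of $P'$ does not meet $\{m=m_0\}$. Thus $c\colon P'\to U$ is proper. Let $d$ be its degree.

To compute $d$ modulo $2$, we adapt the usual gluing argument \cite[Section 7.2]{DK}. We use coordinates $x$ on the Euclidean ball from Section~\ref{sec:manifold}, and write $B_\rho=\{|x|<\rho\}$. Let $\pi\colon M\to\R^4\cup\{\infty\}$ be a smooth map of degree one, equal to the identity on $B_1$ and with $|\pi|\geq1$ elsewhere. Identify $\R^4\cup\{\infty\}$ with $S^4\subset\R^5$ by stereographic projection. For $\lambda>0$, let $\pi_\lambda=\pi/\lambda\colon M\to S^4$, and define
$$\Phi_\lambda(A)=\int_M\pi_\lambda\,|F_A|^2\in\R^5.$$

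Let $J$ be the $\SO(5)$-invariant instanton of charge one on $S^4$. Every instanton of charge one on $S^4$ is a conformal image of $J$ \cite{AHS}. In this five-dimensional family, $J$ is the only member whose energy has center of mass $0\in\R^5$, and the center of mass has invertible derivative at $J$. Both facts hold because the conformal flow towards a point $p\in S^4$ increases the coordinate $\langle\cdot,p\rangle$.

Let $J_\lambda$ be the pullback of $J$ under $x\mapsto x/\lambda$. In the standard gauge away from the origin, $|J_\lambda|=O(\lambda^2/|x|^3)$. Cutting off in this gauge gives a connection $A_\lambda$ on $M$, equal to $J_\lambda$ on $B_{1/2}$ and trivial outside $B_1$. We use the norms
$$\|(a,\xi)\|_\lambda=\|a\|_{L^4}+\|d_{A_\lambda}a\|+|\xi|.$$
In the next two lemmas, constants may depend on $M$, but not on $\lambda$.

\begin{lemma}\label{lem:close}
Let $\lambda_j\to0$, and let $(A_j,\xi_j)$ be solutions with $\Phi_{\lambda_j}(A_j)=0$. Then $m(A_j)\to\infty$, and after gauge transformations, $\|(A_j-A_{\lambda_j},\xi_j)\|_{\lambda_j}\to0$.
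\end{lemma}

\begin{proof}
It suffices to prove this for a subsequence. We write $\lambda=\lambda_j$. Since $\Phi_\lambda(A_j)=0$, at least $3/8$ of the energy lies in $B_{2\lambda}$. Hence $m(A_j)\to\infty$, and Lemma~\ref{lem:bubble} applies at the origin.

Rescale by $\lambda$. The connections are anti-self-dual on larger and larger balls, so they converge to an ideal instanton on $\R^4$ \cite[Section 4.4]{DK}. Its total mass is a positive integer, and therefore equals one. No energy escapes to infinity, so the center of mass on $S^4$ is zero. This excludes a point mass. Thus the limit is $J$, and the convergence is smooth on compact sets.

Fix a large $R$, put $\tau=R^{-2}$, and let $j$ be large. We have a gauge on $B_{4R\lambda}$ in which $A_j$ is close to $J_\lambda$, and a gauge outside $B_{1/4}$ in which $A_j$ is uniformly small. Cut off $A_j$ on $B_{2R\lambda}-B_{R\lambda}$, to get a connection on $B_1$ that is trivial on $B_{R\lambda}$ and equal to $A_j$ outside $B_{2R\lambda}$. Its curvature has norm $O(\tau)$. By (U1), it has a Coulomb gauge in which its $L^4$ norm is $O(\tau)$. In this third gauge, interior estimates give $|x||A_j|=O(\tau)$ for $3R\lambda\leq|x|\leq1/2$.

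The transition functions $g$ on $B_{4R\lambda}-B_{3R\lambda}$ and on $B_{1/2}-B_{1/4}$ therefore satisfy $|x||dg|=O(\tau)$. After constant changes of the middle and outer gauges, they are within $O(\tau)$ of the identity. We can then patch the three gauges so that $\|A_j-A_\lambda\|_{L^4}$ and $\|F_{A_j}-F_{A_\lambda}\|$ are $O(\tau)$. Since $R$ was arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:glue}
For small $\lambda$, the section $(\F,\Phi_\lambda)$ has exactly one zero in $\B$, and this zero is non-degenerate.
\end{lemma}

\begin{proof}
The connection $A_\lambda$ is trivial on $\Omega_\pm$. For $a$ small in $L^4$, the quadratic form $\|ds+as\|^2$ on $L^2_1(\Omega_\pm)$ depends smoothly on $a$, and so does its lowest eigenspace. We identify this space with $\HH$ by projecting the constant sections to it. Since $L^2_1\subset L^4$, the map
$$\Psi(a,\xi)=\bigl(\F(A_\lambda+a,\xi),\ \Phi_\lambda(A_\lambda+a)\bigr)\in L^2\oplus\R^5$$
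has uniformly bounded second derivative on a ball of fixed radius for $\|\cdot\|_\lambda$. Also, $\Psi(0)\to0$ as $\lambda\to0$.

We construct an approximate right inverse for $D\Psi(0)$. Let $R_1$ be a right inverse of $(a,\xi)\mapsto d^+a-\sum h_i^+\xi_i$ on $M$. Let $R_2$ be a right inverse of $d_J^+$ on $S^4$, rescaled by $\lambda$. Both have order $-1$. By conformal invariance, both have bounds independent of $\lambda$ in our norms. Choose a partition of unity $\gamma_1+\gamma_2=1$, with $\gamma_1=0$ on $B_{\sqrt\lambda}$ and $\gamma_2=0$ outside $B_{2\sqrt\lambda}$. Choose logarithmic cut-off functions $\beta_i$, equal to $1$ on the support of $\gamma_i$, such that $\beta_1=0$ on $B_{\lambda^{3/4}}$, $\beta_2=0$ outside $B_{\lambda^{1/4}}$, and $\|d\beta_i\|_{L^4}\to0$. Consider
$$\omega\mapsto\beta_1R_1(\gamma_1\omega)+\beta_2R_2(\gamma_2\omega),$$
where $\beta_1$ multiplies only the $1$-form component. This is a right inverse for $D\F$ up to an error bounded by a multiple of $\sum\|d\beta_i\|_{L^4}+\|\beta_1A_\lambda\|_{L^4}$, which tends to zero.

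Next, multiply the five infinitesimal conformal deformations of $J$ by $\beta_2$. On their span, $D\F$ tends to zero and $D\Phi_\lambda$ tends to an isomorphism. Using them to correct the $\R^5$ component, we obtain uniformly bounded operators $R_\lambda$ with $\|D\Psi(0)R_\lambda-1\|\to0$.

By the contraction mapping principle, there is $\rho>0$ with the following property. For small $\lambda$ and $\|z\|_\lambda\leq\rho$, there is a unique small $w(z)$ with $\Psi(z+R_\lambda w(z))=0$, and $D\Psi$ is surjective at this zero. The equation for $w$ is the identity plus terms of order $-1$. So, for fixed $\lambda$, elliptic bootstrapping shows that $z\mapsto z+R_\lambda w(z)$ preserves the class $L^2_3$ and is continuous in it.

Taking $z=0$ gives a zero of $(\F,\Phi_\lambda)$. All zeros obtained in this way are non-degenerate, and they are isolated in $\B$ because the index is zero. By Lemma~\ref{lem:close}, any zero has a representative $z$ with $\|z\|_\lambda\leq\rho$, and then $w(z)=0$. The path $\tau z+R_\lambda w(\tau z)$, for $\tau\in[0,1]$, joins it through zeros to the one already found. This path must be constant in $\B$.
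\end{proof}

\begin{proposition}\label{prop:odd}
The degree $d$ is odd.
\end{proposition}

\begin{proof}
Fix $\lambda$ so small that the zero from Lemma~\ref{lem:glue} has $m>m_0$, and that on the compact set of solutions with $m=m_0$, the vector $\Phi_\lambda$ points close to $\infty\in S^4$. By Lemma~\ref{lem:bubble}, we can then choose $m_1>m_0+1$ so that $\Phi_\lambda$ is close to $\pi_\lambda\circ c$ for all solutions with $m\geq m_1$.

After a small perturbation, the solutions with $m_0\leq m\leq m_1$ form a compact $5$-manifold. Its boundary is $\partial_0\sqcup\partial_1$, where $m=m_i$ on $\partial_i$. The map $\Phi_\lambda$ has a single, transverse zero on this manifold, and $\Phi_\lambda/|\Phi_\lambda|$ has degree zero on $\partial_0$. Hence it has odd degree on $\partial_1$, and so does $c\colon\partial_1\to M$.

For generic $y\in U$, the set $c^{-1}(y)$ is a compact $1$-manifold with an odd number of ends on $\partial_1$. We have $f>0$ at these ends. By Lemma~\ref{lem:choices}(c), we have $f<0$ at the ends on $\partial_0$. Therefore, the Fredholm problem $\F=0$, $f=0$, $c=y$ has odd Euler number. This number is $d$ modulo $2$.
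\end{proof}

\subsection{Characteristic numbers}
Let $\mu=c_2(\E|_{P\times\{y\}})[P]$, for any $y\in M$. Write $b=b_2(Q_-)$ and $p=b^+(Q_-)$.

\begin{lemma}\label{lem:chern}
We have
$$c_2(\Gamma_+)[P]=\mu,\qquad c_2(\Gamma_-)[P]=\mu-d,\qquad c_2(\E)^2[P\times M]=2\mu+db.$$
\end{lemma}

\begin{proof}
Over $P\times\Omega_\pm$, the map $e_\pm$ is a section of the real rank four bundle $\operatorname{Hom}_\HH(\Gamma_\pm,\E)$. Suitably oriented, this bundle has Euler class $c_2(\E)-c_2(\Gamma_\pm)$.

We have $t\leq0$ when $f=0$. So, by Lemma~\ref{lem:choices}, the section $e_+$ has no zeros on $P\times Q_+^\circ$. The zeros of $e_-$ on $P\times Q_-^\circ$ lie in the tube $\{(A,y)\mid A\in P',\ y\in B_r(c(A))\}$, and $e_-$ has Euler number one on each fiber of the tube. Consequently,
$$c_2(\E)=c_2(\Gamma_+)\ \text{ on }P\times Q_+^\circ,\qquad c_2(\E)=c_2(\Gamma_-)+(c\times1)^*\Delta\ \text{ on }P\times Q_-^\circ.$$
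Here $\Delta$ is the Thom class of the diagonal of $M$, and its pullback is extended by zero from $P'\times Q^\circ_-$. Restricting to $P\times\{y\}$ gives the first two formulas.

For $\alpha\in H_2(M)=H_2(Q_-)\oplus H_2(Q_+)$, consider the slant product $c_2(\E)/\alpha\in H^2(P)$. It vanishes for $\alpha\in H_2(Q_+)$. For $\alpha\in H_2(Q_-)$, it is the pullback under $c$ of the Poincar\'e dual of $\alpha$ in $H^2_c(U)$. The product of two such classes evaluates on $P$ to $d$ times the intersection number. Thus the K\"unneth component of $c_2(\E)$ in $H^2(P)\otimes H^2(M)$ has square $db$. The only other components lie in $H^4(P)$ and $H^4(M)$, and they contribute $2\mu$.
\end{proof}

\begin{proposition}\label{prop:key}
Formula \eqref{eq:key} holds.
\end{proposition}

\begin{proof}
The index theorem for families \cite{AS} gives
$$\ch(\ind(R))=-\int_M\ch(R)\bigl(2+(1+b^+)\omega\bigr),$$
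where $\omega$ is the positive generator of $H^4(M)$. Writing $c_2=c_2(\E)$, we have
$$\ch(\E)=2-c_2+\tfrac1{12}c_2^2,\qquad \ch(\ad\E\otimes\mathbb{C})=3-4c_2+\tfrac43c_2^2,$$
and similarly for the $\Gamma_i$. By Lemma~\ref{lem:chern}, $\sum_ic_2(\Gamma_i)[P]=b^+\mu-dp$. Substituting in \eqref{eq:bundles}, we obtain
\begin{align*}
3\sigma(P)=\ch_2(TP\otimes\mathbb{C})[P]&=-\tfrac83(2\mu+db)+4\mu+4dp,\\
-c_2(I)[P]=\ch_2(I)[P]&=-\tfrac16(2\mu+db)+\mu+dp.
\end{align*}
Add twice the second line to the first. The terms in $\mu$ cancel, leaving
$$3\sigma(P)-2c_2(I)[P]=3d(2p-b)=3d\,\sigma(Q_-).$$
The integer $d$ is odd by Proposition~\ref{prop:odd}.
\end{proof}

The statements from the introduction now follow.

\begin{proof}[Proof of Theorem~\ref{thm:fiber}]
By Propositions~\ref{prop:vanish} and \ref{prop:model}, we have $c_2(I)[P]=0$. Hence $\sigma(P)=d\,\sigma(Q_-)=\pm8d\kappa$, with $d$ odd. The manifold $P$ is smooth, closed and spin, so its signature is divisible by $16$. Therefore $\kappa=0$, and the theorem follows from \eqref{eq:ks}.
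\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N=S^1\times\Sigma$. It embeds in $S^4$ as the boundary of a tubular neighborhood of $\Sigma$. We claim that every representation $\pi_1(N)\to\Sp(2)$ can be deformed to the trivial one, so that its Chern-Simons invariant is zero. For $N=T^3$ this is clear, because commuting elements of $\Sp(2)$ lie in a common maximal torus.

In general, decompose the representation into eigenspaces for the holonomy $g$ around $S^1$. Each pair of non-real eigenvalues can be moved to $1$ without changing the representation of $\pi_1(\Sigma)$. We are left with representations of $\pi_1(\Sigma)$ into the symplectic groups of the $\pm1$ eigenspaces. These groups are simply connected, so the representations can be deformed to trivial ones \cite{HoLiu}. After that, we can deform $g$ to $1$.

Thus Theorem~\ref{thm:fiber} applies to every fibration of $T^2\times\Sigma$ over $S^1$ with fiber $N$. Examples are the maps $(z_1,z_2,x)\mapsto z_i\,u(x)$, for $i=1,2$ and any smooth $u\colon\Sigma\to S^1$. Their classes generate $H^1(T^2\times\Sigma;\Z)$, so their fibers generate $H_3(T^2\times\Sigma;\Z/2)$. Hence $\cs(h)=0$.
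\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:scob}]
By \cite[Section 11.5]{FQ}, there is a homeomorphism $h\colon X\to T^4$. Its mapping cylinder is a $5$-manifold whose relative Kirby-Siebenmann class vanishes, so the smooth structure on its boundary extends to the interior \cite{KS}. This gives a smooth $s$-cobordism. Its product with a circle has dimension six, and is trivial by the $s$-cobordism theorem.
\end{proof}

\section{Further directions}

The hypothesis on Chern-Simons invariants prevents an instanton of charge one from breaking into two pieces of fractional charge, one near each of $Q_\pm$. Without it, Lemma~\ref{lem:neck} is no longer available. We expect that the broken solutions contribute the same amount for $Z$ as for the standard $N\times\R$, but we have not proved this.

\begin{conjecture}
The conclusion of Theorem~\ref{thm:fiber} holds for every closed, oriented $3$-manifold $N$.
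\end{conjecture}

A first case to consider is the Heisenberg nilmanifold. Together with Theorem~\ref{thm:fiber}, it would extend Theorem~\ref{thm:main} to the Kodaira-Thurston manifold.

One can also ask whether $\cs(h)$ vanishes for all homeomorphisms between closed, smooth, aspherical $4$-manifolds. Our argument needs a neck with zero intersection form, so that the forms $h_i$ can be kept away from the instantons of intermediate size. The stable realization theorem of \cite{Galvin} shows that some condition of this kind is necessary. It is not clear what to expect for hyperbolic $4$-manifolds, or for products of two surfaces of higher genus.

Finally, we constructed $P$ only up to cobordism. Finer information about the moduli space might help to decide whether a smooth homotopy $4$-torus must be diffeomorphic to $T^4$.

\end{document}
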